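# The limit shape of geometric RSK and the surface tension of the Whittaker interface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the limit shape of the geometric RSK correspondence with inverse-gamma weights, for every temperature and aspect ratio. This is the positive-temperature analogue of the Marchenko–Pastur law, and it gives the free energy of a macroscopic number of non-intersecting log-gamma polymers. We also prove that the gradient interface with potential $e^t$ has a surface tension, and we compute it. Both formulas come from the ground state of the periodic quantum Toda chain, whose thermodynamic limit we derive rigorously.

## 1. Introduction

Fix $\mu>0$, and let $W_{ij}$ be independent with $1/W_{ij}\sim\mathrm{Gamma}(\mu)$. Let $\tau_k(n,m)$ be the sum, over $k$-tuples of disjoint up-right paths from $(1,i)$ to $(n,m-k+i)$, $1\le i\le k$, of the product of the weights visited. Put $\tau_0=1$ and
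$$\lambda(n,m,k)=\log\frac{\tau_k(n,m)}{\tau_{k-1}(n,m)},\qquad (n,m,k)\in\mathcal W=\{1\le k\le n\wedge m\}.$$
The vector $\lambda(n,m,\cdot)$ is the shape produced by geometric RSK, and its law is the Whittaker measure. Throughout, $\psi=\Gamma'/\Gamma$.

### Previous results

We use three known facts.

**(K1)** ([COSZ]; see [JO, Prop. 3.2].) For $n\vee m=N$, place $\lambda(n,m,k)$ in the cell $(n-k+1,m-k+1)$. The resulting array $\phi$ on $\{1,\dots,N\}^2$ has density proportional to
$$\exp\Big(-e^{-\phi(1,1)}-\sum_{c,\,i}e^{\phi(c)-\phi(c+e_i)}-\mu\sum_j\phi(j,j)\Big).$$

**(K2)** ([Se, Thm 2.4].) For $x,y>0$, the ratio $\lambda(\lfloor xN\rfloor,\lfloor yN\rfloor,1)/N$ converges in probability to
$$u^+(x,y)=\inf_{0<\theta<\mu}\{-x\psi(\theta)-y\psi(\mu-\theta)\}.$$

**(K3)** ([CSS, §7]; see also [OO].) For $x>y>0$, the ratio $\lambda(\lfloor xN\rfloor,\lfloor yN\rfloor,\lfloor yN\rfloor)/N$ converges in probability to
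$$u^-(x,y)=\sup_{\theta>0}\{(x\wedge y)\psi(\theta)-(x\vee y)\psi(\mu+\theta)\}.$$

The last result is stated in [CSS] for the strict-weak polymer $Z(t+1,j)=Y_{t,j}Z(t,j)+Z(t,j-1)$, with $Z(0,j)=1_{j=1}$ and Gamma weights. Reading off, column by column, the cells missed by $k-1$ paths shows that $\tau_{k-1}(n,k)/\tau_k(n,k)$ has the law of $Z(n,k)$.

Johnston and O'Connell [JO] extended (K2) to any fixed number of paths. They conjectured that the interface in (K1) has a surface tension and a limit shape $\xi_\mu$ (Conjectures 4.2 and 4.4). They identified the boundary values of $\xi_\mu$, but proposed no formula for its interior values or for the surface tension.

At zero temperature the shape is given by the Marchenko–Pastur law. There, Johnston and Prochno [JP] computed the surface tension and proved a large deviation principle. They describe theirs as the only explicit surface tension known to them for a non-Gaussian $\nabla\phi$ model in dimension at least two. At positive temperature, Dauvergne and Syed [DS] found the heights of high-index curves of the KPZ line ensemble, which is a different regime. I know of no previous law of large numbers for $\lambda(n,m,k)$ when both $k$ and $n\wedge m-k$ are macroscopic.

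### New results

Put $K(s)=\operatorname{Re}\psi(1+is)$. For $B>0$, consider the linear problem
$$\pi\rho(s)-\int_{-B}^BK(s-s')\rho(s')\,ds'=\frac L2\quad(|s|\le B),\qquad\int_{-B}^B\rho=1.\tag{1}$$
Up to normalisation, this is Sutherland's asymptotic Bethe ansatz equation for the quantum Toda lattice [Su]. We show that it has a unique solution $(\rho,L)$, and that $B\mapsto L$ is a decreasing bijection from $(0,\infty)$ onto $\mathbb R$. Write $\rho_L$ for the solution, extended by zero. For $\theta>0$, define
$$g(\theta,L)=-\int\operatorname{Re}\psi(\theta+is)\,\rho_L(s)\,ds,\qquad g(-\theta,L)=L-g(\theta,L),\qquad g(0,L)=\frac L2 .$$
Define the linear forms
$$\Pi_{\theta,L}(x,y,\alpha)=x\,g(\theta,L)+y\,g(\mu-\theta,L)-\alpha L$$
and the cone $\mathcal C=\{(x,y,\alpha):0<\alpha<x\wedge y\}$.

**Theorem A (limit shape).** *For each $z\in\mathcal C$, the function $(\theta,L)\mapsto\Pi_{\theta,L}(z)$ has exactly one critical point in $\mathbb R^2$. The critical value $u(z)$ is real-analytic and homogeneous of degree one, and it extends continuously to $\overline{\mathcal C}$. Almost surely and in $L^1$,*
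$$\frac1N\max_{(n,m,k)\in\mathcal W,\ n+m\le N}\big|\lambda(n,m,k)-u(n,m,k)\big|\longrightarrow0.$$

In the notation of [JO], this says that $\xi_\mu(s,t)=u(1,1-t+s,s)$ for $s\le t$. Summing over $k$ gives the many-path free energy:
$$\frac1{N^2}\log\tau_{\lfloor\alpha N\rfloor}(\lfloor xN\rfloor,\lfloor yN\rfloor)\longrightarrow\int_0^\alpha u(x,y,a)\,da .$$
This also proves [JO, Conjecture 2.9] for log-gamma weights. We identify the shape directly, and neither use nor prove the variational characterisation proposed in [JO].

For the square, the formula becomes
$$u(1,1,\alpha)=\max_{L\in\mathbb R}\{2g(\mu/2,L)-\alpha L\}.\tag{2}$$
Near the top edge, let $\theta_0$ be the minimiser in (K2). Then, as $\alpha\downarrow0$,
$$u^+(x,y)-u(x,y,\alpha)\sim\gamma\Big(\frac{3\pi\alpha}2\Big)^{2/3},\qquad 2\gamma^3=-x\psi''(\theta_0)-y\psi''(\mu-\theta_0).\tag{3}$$

For $\eta\in\mathbb R^2$, let $Z_N(\eta)$ be the integral of $\exp(-\sum e^{\phi(c+e_i)-\phi(c)})$ over the interior values of $\phi:\{1,\dots,N\}^2\to\mathbb R$, with $\phi(c)=\eta\cdot c$ on the boundary.

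**Theorem B (surface tension).** *For every $\eta\in\mathbb R^2$,*
$$-\lim_{N\to\infty}\frac{\log Z_N(\eta)}{N^2}=\max_{\theta\ge0}\Big\{\theta\max(\eta_1,\eta_2)-\int\log|\Gamma(\theta+is)|\,\rho_{-\eta_1-\eta_2}(s)\,ds\Big\}.$$

**Method.** Sections 2 and 3 construct $u$. On a cylinder, the transfer operator of the interface is Baxter's $Q$-operator for the periodic Toda chain. Section 4 locates the zeros of its top eigenvalue and deduces the thermodynamic limit, and Section 5 derives Theorem B. Section 6 replaces geometric RSK by a monotone growth model with the same one-point laws, for which the $\Pi_{\theta,L}$ are macroscopic solutions. Section 7 shows by comparison that $\lambda$ follows their envelope $u$.

## 2. The integral equation

Put $I=[-B,B]$ and $P_\theta(s)=\theta/(\pi(\theta^2+s^2))$. The function $K$ increases with $|s|$, and $K(s)=\log(1+|s|)+O(1)$.

**Lemma 1.** *Problem (1) has a unique solution. It depends analytically on $B$, and $\rho$ is even and positive on $I$. Moreover*
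$$L'(B)=-4\pi\rho(B)^2,\qquad L=\pi/B-2\log(1+B)+O(1).\tag{4}$$

*Proof.* If $\sigma\in L^2(I)$ is real with $\int\sigma=0$, Gauss's integral for $\psi$ gives
$$\langle\sigma,\pi\sigma-K*\sigma\rangle=\int_0^\infty\frac{|\hat\sigma(t)|^2}{1-e^{-t}}\,dt.\tag{5}$$
This proves uniqueness, hence evenness, and existence follows from the Fredholm alternative. After rescaling to $[-1,1]$, the system for $(B\rho(B\,\cdot),BL)$ is invertible and analytic in $B$. This remains true at $B=0$, where its solution is $(1/2,\pi)$.

Extend $\rho|_I$ to the line by $w=(L/2+K*\rho)/\pi$, and put $\omega=w1_{I^c}=w-\rho$. For $\theta>0$,
$$P_\theta*K=\operatorname{Re}\psi(1+\theta+i\,\cdot)=\operatorname{Re}\psi(\theta+i\,\cdot)+\pi P_\theta.$$
Therefore
$$\pi P_\theta*\omega=L/2+\operatorname{Re}\psi(\theta+i\,\cdot)*\rho.\tag{6}$$
Taking $\theta=1$ gives $w=P_1*(w1_{I^c})$. Since $w\to+\infty$ at infinity, $w$ attains its minimum. Since $P_1*1_{I^c}<1$, this equation rules out a nonpositive minimum. So $w>0$.

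Let a dot denote $\partial_B$. The measure $\dot\rho=\dot w1_I+w(B)(\delta_B+\delta_{-B})$ has mass zero, and $\pi\dot w=L'/2+K*\dot\rho$. Integrating this against $\rho$ gives $0=L'/2+2\pi w(B)^2$. The estimate for $L$ follows by averaging (1) over $I$. ∎

Put $h=L/2-g$, which is odd in $\theta$, and put $q=h_\theta$.

**Lemma 2.** *Let $r=\max(|\theta|,B)$.*

*(a) The function $h$ is real-analytic on $\mathbb R^2$, and $h_{LL}+B'(L)^2h_{\theta\theta}=0$.*

*(b) We have $q>0$, $q_\theta<0$ for $\theta>0$, and $|\partial_\theta\log q|\le2/r$.*

*(c) For $\theta>0$ we have $g_{LL}<0$ and $0<g_L<1/2$. As $L\to\infty$, locally uniformly in $\theta>0$, we have $g\to-\psi(\theta)$, $q\to\psi'(\theta)$ and $Lg_L\to0$.*

*(d) We have $|\partial_\theta h_L|\le1/r$.*

*Proof.* Evaluating (6) at $s=0$ and using oddness gives, for all real $\theta$,
$$h=2\int_B^\infty\frac{\theta\,w(s)}{\theta^2+s^2}\,ds=2\int_{[B,\infty)}\arctan(\theta/s)\,d\omega(s).\tag{7}$$
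The first expression shows analyticity. The Stieltjes measure $d\omega$ is positive on $[B,\infty)$, because $w(B)>0$ and $w$ increases there. So $q=2\int s(\theta^2+s^2)^{-1}d\omega$, which gives (b).

For the equation in (a), consider the distribution $\sigma=\partial_L^2\rho_L-B'(L)^2\partial_s^2\rho_L$. The $\delta'$ terms at $\pm B$ cancel. Thus $\sigma=\sigma_0+c(\delta_B+\delta_{-B})$, with $\sigma_0$ continuous on $I$. It has mass zero, and (1) gives $\pi\sigma_0=K*\sigma$ on $I$. Integrating against $\rho$ gives $2\pi c\,w(B)=0$. So $c=0$, and (5) gives $\sigma=0$. Since $\operatorname{Re}\psi(\theta+is)$ is harmonic, the equation holds for $\theta>0$, and hence everywhere.

As $L\to\infty$ we have $\rho_L\to\delta_0$, which gives the limits of $g$ and $q$. By (a) and (b), $g_{LL}<0$ for $\theta>0$. A strictly concave function with a finite limit at $+\infty$ is strictly increasing, so $g_L>0$. Concavity also gives $Lg_L\le2(g(\theta,L)-g(\theta,L/2))\to0$.

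Differentiating $w=P_1*(w1_{I^c})$ gives
$$\dot w=P_1*(\dot w1_{I^c})-w(B)\big(P_1(\cdot-B)+P_1(\cdot+B)\big).$$
At infinity $\dot w\to L'/(2\pi)<0$, and this equation rules out a nonnegative maximum. So $\dot w<0$. By (7) and $B'(L)<0$,
$$h_L=\int_{[B,\infty)}\frac{\theta}{\theta^2+s^2}\,\nu(ds)$$
for a nonzero positive measure $\nu$. Thus $0<h_L<1/2$ for $\theta>0$, which completes (c). Finally,
$$|\partial_\theta h_L|\le\int\frac{\nu(ds)}{\theta^2+s^2}\le2\int\frac{\nu(ds)}{r^2+s^2}=\frac{2h_L(r,L)}r\le\frac1r.\qquad∎$$

## 3. The function $u$

**Proposition 3.** *For $z\in\mathcal C$, the critical point $(\theta,L)$ of $\Pi_{\theta,L}(z)$ exists and is unique. The function $u$ is analytic, with differential $du(z)=\Pi_{\theta,L}$. It extends continuously to $\overline{\mathcal C}$, with values $u^+$ at $\alpha=0$ and $u^-$ at $\alpha=x\wedge y$.*

*Proof.* Suppressing $L$, the critical point equations are
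$$x\,q(\theta)=y\,q(\theta-\mu),\qquad\alpha=x\,g_L(\theta)+y\,g_L(\mu-\theta).\tag{8}$$
We consider them for all $x,y>0$ and $\alpha\in\mathbb R$. Note that $0<g_L<1$ everywhere, and that
$$g_L(\theta)+g_L(\mu-\theta)=1-h_L(\theta)+h_L(\theta-\mu).\tag{9}$$

*Escaping critical points.* Suppose that $z_j\to(x,y,\alpha)$ with $x,y>0$, and that corresponding critical points leave every compact set. Along a subsequence, one of two cases occurs.

1. $\max(|\theta_j|,B_j)\to\infty$. Then Lemma 2(b) gives $x=y$, and Lemma 2(d) with (9) gives $\alpha=x=y$.
2. $B_j\to0$ and $\theta_j\to\theta\in\mathbb R$. By Lemma 2(b,c), $q\to\infty$ as $(\theta,B)\to(0,0)$. So (8) forces $\theta\notin\{0,\mu\}$ and $x\psi'(|\theta|)=y\psi'(|\mu-\theta|)$. If $0<\theta<\mu$ then $\alpha=0$. If $\theta>\mu$ then $\alpha=y<x$. If $\theta<0$ then $\alpha=x<y$.

So the critical points are locally uniformly bounded over each of the connected open sets $\mathcal C$ and $\mathcal C'=\{x,y>0,\ \alpha>x\wedge y\}$.

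*Counting.* The nonconstant analytic function $(\theta,L)\mapsto\Pi_{\theta,L}(z)$ solves the elliptic equation of Lemma 2(a). At a critical point, its first nonconstant Taylor term is therefore, in suitable linear coordinates, a harmonic polynomial of degree $d\ge2$. So the point is an isolated zero of the gradient, of index $1-d\le-1$. The index is $-1$ exactly when the point is nondegenerate.

By homotopy invariance, the total index is constant on $\mathcal C$ and on $\mathcal C'$. At $z=(1,1,2g_L(\mu/2,L_0))\in\mathcal C$, the only solution of (8) is $(\mu/2,L_0)$. It is nondegenerate because $g_{LL}\neq0$ there. Hence every $z\in\mathcal C$ has exactly one critical point, and it is nondegenerate. The implicit function theorem gives analyticity and the formula for $du$.

There are no critical points when $\alpha>x+y$, and hence none on $\mathcal C'$. There are none when $\alpha=x\wedge y$, because a zero of nonzero index would persist into $\mathcal C'$. There are none when $\alpha=0$, because $g_L>0$.

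*Faces of the cone.* As $z$ approaches an open face of $\mathcal C$, the critical point must therefore escape as in case 2. Put $\tilde g=g-Lg_L$, which is odd in $\theta$. By (8),
$$u=x\tilde g(\theta)+y\tilde g(\mu-\theta),$$
and by Lemma 2(c), $\tilde g\to-\operatorname{sgn}(\theta)\psi(|\theta|)$. So $u$ tends to a stationary value of the expression in (K2) or (K3). That stationary point is unique and is the extremum. For (K2) this follows from convexity, and for (K3) from strict log-convexity of $\psi'$.

*Edges of the cone.* The functions $u^\pm$ are continuous on the closed quadrant, with $u^\pm(x,0)=-x\psi(\mu)$ and $u^-(x,x)=0$. By symmetry, assume $x\ge y$.

Equations (8), (9) and Lemma 2(d) give $\alpha\ge y(1-\mu/B)$. By (4),
$$u_\alpha=-L\le C-2\log(1-\alpha/y).$$
Put $J(a)=\int_a^1(C-2\log(1-t))\,dt$. Integrating in $\alpha$ gives
$$u^-(x,y)-yJ(\alpha/y)\le u(x,y,\alpha)\le u^+(x,y)+yJ(0),$$
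first for $x>y$ and then, by continuity, for $x=y$. This proves continuity at $y=0$, and it shows that $\liminf u\ge0$ at the ridge $x=y=\alpha$.

For the opposite bound, (8) gives $\theta\ge\mu/2$. So $u_x=g(\theta,L)\le-\psi(\mu/2)$, and $u(x,y,\alpha)\le u(y,y,\alpha)+C(x-y)$. When $x=y$ we have $\theta=\mu/2$ and $\alpha/y=2g_L(\mu/2,L)$. Hence $L\to-\infty$ as $\alpha/y\to1$, and eventually
$$u(y,y,\alpha)=(y-\alpha)L-2y\,h(\mu/2,L)\le0.\qquad∎$$

Formula (2) follows from $\theta=\mu/2$ and concavity in $L$. For (3), analyticity of the rescaled problem at $B=0$ gives
$$g=-\psi(\theta)+\psi''(\theta)B^2/6+O(B^3),\qquad L=\pi/B+O(1),$$
and both expansions can be differentiated. Then (8) gives $\alpha\sim2\gamma^3B^3/(3\pi)$. Integrating $u_\alpha=-L$ gives (3).

**Remark.** Put $B=\mu b$ in (2) and let $\mu\to0$. Then $\mu\,u(1,1,\alpha)$ tends to $v=\max_{b>0}(2\arctan 2b-\pi\alpha)/b$. This satisfies $-d\alpha/dv=\frac1{2\pi}\sqrt{(4-v)/v}$, which is the Marchenko–Pastur density.

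## 4. The periodic Toda chain

Fix an odd $p\ge3$ and $L\in\mathbb R$, and put $\kappa=e^{-L/2}$. For $\phi,\phi'\in\mathbb R^{\mathbb Z/p}$, set
$$a_k=\kappa e^{\phi_k-\phi'_k},\qquad b_k=\kappa e^{\phi'_{k+1}-\phi_k},\qquad D=\sum_k(\phi_k-\phi'_k),\qquad H=\sum_k(a_k+b_k).$$
Baxter's kernel is $Q_\theta(\phi,\phi')=e^{\theta D-H}$. Its commutativity and equation (12) below are due to Pasquier and Gaudin [PG]. We include short proofs.

### 4.1 The top eigenvalue

The substitution $t\mapsto\log(A/A')-t$ gives
$$\int e^{-\nu t-Ae^{-t}-A'e^t}dt=(A'/A)^\nu\int e^{\nu t-Ae^{-t}-A'e^t}dt.\tag{10}$$
In $(Q_\theta Q_{\theta'})(\phi,\phi'')$, the integral over $\phi'$ factorises into such integrals, with
$$\nu=\theta-\theta',\qquad A_k=\kappa(e^{\phi_k}+e^{\phi''_{k+1}}),\qquad A'_k=\kappa(e^{-\phi_{k-1}}+e^{-\phi''_k}).$$
Since $\prod A_k/A'_k=e^{\sum\phi+\sum\phi''}$, identity (10) shows that the kernels commute. They also commute with cyclic shifts. The transpose of $Q_\theta$ is $Q_{-\theta}$ composed with a cyclic shift.

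The $2p$ increments $\phi_k-\phi'_k$ and $\phi'_{k+1}-\phi_k$ sum to zero. So the kernel decays doubly exponentially modulo a common additive constant. It therefore defines a Hilbert–Schmidt operator on $L^2(\mathbb R^p/\mathbb R\mathbf 1)$, continuous in $(\theta,L)$.

By Jentzsch's theorem, $Q_0$ has a simple top eigenvalue with a positive unit eigenfunction $\Omega$, which is smooth and bounded. By commutativity, $\Omega$ is shift invariant, and $Q_\theta\Omega=Q_\theta^{\mathsf T}\Omega=\Lambda(\theta)\Omega$. The function $\Lambda(\theta)=\langle\Omega,Q_\theta\Omega\rangle$ is even and entire, and it is the Laplace transform of a positive measure. For real $\theta$, Schur's test shows that $Q_\theta$ has norm $\Lambda(\theta)$ on the quotient, and norm at most $\Lambda(\theta)$ on $L^2(\mathbb R^p)$.

Put $f_p=p^{-1}\log\Lambda$. On $\mathbb R$ this is even and convex. We claim that it is locally bounded uniformly in $p$, and that
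$$f_p(\theta)=L\theta/2+\log\Gamma(\theta)+o(1)\quad\text{as }\theta\to\infty,\text{ uniformly in }p.\tag{11}$$
Dropping the $b_k$ gives $\Lambda\le(\kappa^{-\theta}\Gamma(\theta))^p$ for $\theta>0$. For the lower bound, test $Q_\theta$ on the indicators of the cubes $[0,r]^p$ and $([-1,r+1]-\log(\theta/\kappa))^p$. With $\gamma_\theta\sim\mathrm{Gamma}(\theta)$, this gives
$$f_p(\theta)\ge\frac{L\theta}2+\log\Gamma(\theta)+\log\mathbb P\big(|\log(\gamma_\theta/\theta)|\le1\big)-\frac{\kappa^2e^{r+1}}\theta-\frac12\log\Big(1+\frac2r\Big).$$
These bounds prove both claims. They also show that $\Lambda$ is nonconstant and of order at most one. By Hadamard's theorem, $\Lambda(\theta)=\Lambda(0)\prod(1-\theta^2/\zeta^2)$, the product being over pairs of zeros $\pm\zeta$.

Now sum over the matchings $\mathcal M$ of the cycle $\mathbb Z/p$, including the empty one, to define
$$\mathsf t(\theta)=\sum_{\mathcal M}\ \prod_{\{k,k+1\}\in\mathcal M}\kappa^2e^{\phi_{k+1}-\phi_k}\prod_{k\text{ unmatched}}(\theta-\partial_{\phi_k}).$$
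When this acts on $Q_\theta$, a matched pair contributes $b_ka_{k+1}$, and an unmatched index contributes $a_k-b_k$. Expand in cyclic words in the letters $a,b$. A word with $j$ occurrences of $ba$ has coefficient $\pm(1-1)^j$, so only the two constant words survive:
$$\mathsf t(\theta)Q_\theta=\Big(\prod a_k-\prod b_k\Big)Q_\theta=\kappa^p(Q_{\theta+1}-Q_{\theta-1}).$$
Applying this to $\Omega$ and evaluating at one point gives
$$T(\theta)\Lambda(\theta)=\Lambda(\theta+1)-\Lambda(\theta-1),\tag{12}$$
where $T(\theta)=\kappa^{-p}\prod_{j=1}^p(\theta-t_j)$ is a real polynomial.

### 4.2 The zeros

**Lemma 4.** *All zeros of $\Lambda$ are purely imaginary.*

*Proof.* We first show that their real parts are bounded. Put $G(\theta)=\kappa^{-p\theta}\prod_j\Gamma(\theta-t_j)$ and $R=\Lambda/G$. By (12),
$$R(\theta+1)=R(\theta)+\frac{R(\theta-1)}{T(\theta)T(\theta-1)}.\tag{13}$$
The coefficients are summable along $\theta+n$ for large $n$. So $R(\theta+n)$ converges locally uniformly to an entire $1$-periodic function $R_\infty$. We have $|\Lambda(\theta)|\le\Lambda(\operatorname{Re}\theta)$ and $|G(\theta+n)/G(\operatorname{Re}\theta+n)|\to1$. Hence $R_\infty$ is bounded, so it is a constant $c$. For large real $\theta$ the sequence $R(\theta+n)$ is positive and increasing, so $c>0$. Thus the zeros in any strip $|\operatorname{Im}\theta|\le Y$ have bounded real parts.

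Choose $Y$ so large that, whenever $|\operatorname{Im}\theta|\ge Y$,
$$\sum_{n\in\mathbb Z}|T(\theta+n)T(\theta+n-1)|^{-1}\le\tfrac1{10},\qquad\operatorname{Re}(G'/G)(\theta)\ge1.$$
The second condition can be met because $\operatorname{Re}\psi(\theta)=\log|\theta|+O(1)$ on $|\operatorname{Im}\theta|\ge1$.

Let $z$ be a zero with $|\operatorname{Im}z|\ge Y$ and $\operatorname{Re}z>0$. Iterating (13) from $R(z)=0$ gives $|c-R(z+1)|\le|R(z+1)|/9$. The same holds for the zero $-\bar z$. By (12),
$$|\Lambda(1+z)|=|\Lambda(z-1)|=|\Lambda(1-\bar z)|.$$
Hence $|G(1+z)|\le2|G(1-\bar z)|$, which forces $2\operatorname{Re}z\le\log2$.

So $\Delta=\sup\{\operatorname{Re}z:\Lambda(z)=0\}$ is finite. We finish with de Bruijn's strip argument [dB]. If $\Delta>0$, pick a zero $z$ whose real part $x>0$ satisfies $x^2+1>\Delta^2$. For any zero $\zeta$,
$$|z+1-\zeta|^2|z+1+\bar\zeta|^2-|z-1-\zeta|^2|z-1+\bar\zeta|^2=8x\big(x^2+1-(\operatorname{Re}\zeta)^2+(\operatorname{Im}(z-\zeta))^2\big)>0.$$
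The zero set is invariant under $\zeta\mapsto-\bar\zeta$. So the product formula gives $|\Lambda(z+1)|>|\Lambda(z-1)|$, contradicting (12). ∎

Write the zeros as $\pm is_j$, with $0<s_1\le s_2\le\cdots$.

**Lemma 5.** *All zeros of $T$ lie in the segment $i(-s_1,s_1)$.*

*Proof.* Let $\Theta(s)=\arg\Lambda(1+is)$, with $\Theta(0)=0$. This function is odd, and
$$\Theta'(s)=\sum_{j,\pm}\frac1{1+(s\pm s_j)^2}>0.$$
By (12), $T(is)\Lambda(is)=2i\operatorname{Im}\Lambda(1+is)$. Therefore $\Theta(s_1)\in\pi\mathbb Z$. By the theorems of Vitali and Hurwitz, $\Theta(s_1)$ is continuous in $L$, so it is constant. We estimate it as $L\to\infty$.

Put $\theta=\zeta/(pL)$ and, for $k\in\mathbb Z$,
$$X_k=\frac{\phi_k-kL}{pL},\qquad X'_k=\frac{\phi'_k-kL+L/2}{pL},$$
so that $X_0=X_p+1$. In these coordinates, $(pL)^{-p}Q_\theta$ converges in Hilbert–Schmidt norm on the quotient to the operator with kernel
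$$e^{\zeta(\frac12+\sum_{k=1}^p(X_k-X'_k))}\prod_{k=1}^p1\{X_k<X'_k<X_{k-1}\}.$$
Dominated convergence applies because $e^{pLt}\ge e^t-1$ when $pL\ge1$.

Consider $\det[e^{2\pi irX_k}]$, with $|r|\le(p-1)/2$ and $1\le k\le p$, on the region $X_0>\dots>X_p$. It is a constant multiple of the positive function $\prod_{j<k}\sin\pi(X_j-X_k)$. Apply the limiting kernel to it, column by column. With $v_r(X)=e^{(2\pi ir-\zeta)X}$, the entries become
$$\frac{v_r(X_k)-v_r(X_{k-1})}{\zeta-2\pi ir},\qquad\text{where } v_r(X_0)=e^{-\zeta}v_r(X_p).$$
So the determinant is an eigenfunction, with eigenvalue
$$\Lambda_\infty(\zeta)=\frac{2\sinh(\zeta/2)}{\prod_{|r|\le(p-1)/2}(\zeta-2\pi ir)}.$$
The same holds for the transpose. For real $\zeta$, this eigenvalue is therefore the operator norm.

It follows that $(pL)^{-p}\Lambda(\zeta/(pL))\to\Lambda_\infty(\zeta)$ for real $\zeta$, and by Vitali's theorem locally uniformly on $\mathbb C$. Hurwitz's theorem gives $pLs_1\to\pi(p+1)$.

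Since $s_1\to0$, the series for $\Theta'$ gives $\Theta(s_1)\sim s_1\Theta'(0)$. By log-convexity, for fixed $\zeta>0$ and large $L$,
$$\Theta'(0)=\frac{\Lambda'}{\Lambda}(1)\ge\frac{\Lambda'}\Lambda\Big(\frac\zeta{pL}\Big)\sim pL\,\frac{\Lambda_\infty'}{\Lambda_\infty}(\zeta).$$
The last ratio tends to $1/2$ as $\zeta\to\infty$. Thus $\Theta(s_1)\ge\pi(p+1)/2$ for every $L$.

The $p$ points at which $\Theta=\pi r$, $|r|\le(p-1)/2$, therefore lie in $(-s_1,s_1)$. At these points $T\Lambda$ vanishes and $\Lambda$ does not. So they account for all $p$ zeros of $T$. ∎

### 4.3 The thermodynamic limit

**Theorem C.** *For all real $\theta$ and $L$, as $p\to\infty$ through odd integers,*
$$f_p(\theta)\to f(\theta,L):=\frac{L|\theta|}2+\int\log\big|\Gamma(|\theta|+is)\big|\,\rho_L(s)\,ds,\qquad f_p'(\theta)\to h(\theta,L).$$

*Proof.* On $\operatorname{Re}\theta>0$, the function
$$h_p(\theta)=\frac{\Lambda'(\theta)}{p\Lambda(\theta)}=\frac1p\sum_j\Big(\frac1{\theta-is_j}+\frac1{\theta+is_j}\Big)$$
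has positive real part, and $h_p(1)$ is bounded. So every subsequence has a further subsequence along which $h_p\to h_\infty$ locally uniformly and $s_1\to B\in[0,\infty]$. By (11) and convexity,
$$h_\infty(\theta)=L/2+\log\theta+o(1)\qquad(\theta\to+\infty).\tag{14}$$
In particular $\operatorname{Re}h_\infty>0$. If $B=\infty$, then $h_p(\theta)/h_p(1)\to\theta$, which contradicts (14). So $B<\infty$. By Lemma 5, we may assume that the empirical measures of the points $t_j/i$ converge to a probability measure $\rho$ on $[-B,B]$.

For $x>0$ we have $|\Lambda(x-1+is)|=|\Lambda(|x-1|+is)|$, and $\partial_x\log|\Lambda(x+is)|=p\operatorname{Re}h_p$. Hence $\Lambda(\theta-1)/\Lambda(\theta+1)\to0$ locally uniformly on $\operatorname{Re}\theta>0$. Taking logarithmic derivatives in (12) gives
$$h_\infty(\theta+1)-h_\infty(\theta)=\int\frac{\rho(ds)}{\theta-is}.$$
So $h_\infty(\theta)-\int\psi(\theta-is)\rho(ds)$ is periodic. By (14), it equals $L/2$. Taking real parts,
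$$\operatorname{Re}h_\infty(\varepsilon+is)=\frac L2+\int\operatorname{Re}\psi\big(1+\varepsilon+i(s-s')\big)\rho(ds')-\pi P_\varepsilon*\rho(s).$$
The left side is nonnegative, so $\rho$ has a bounded density and $B>0$. For $|s|<B$, the series for $h_p$ shows that the left side is at most $C_s\varepsilon\,h_\infty(1)$. Letting $\varepsilon\to0$ gives (1).

By Lemma 1, $\rho=\rho_L$, so $h_p\to h$ on $\theta>0$ along the full sequence. Equation (11) fixes the constant of integration. Evenness and convexity extend the conclusions to all real $\theta$. ∎

### 4.4 Stationary chains

For real $\theta$, define the Markov kernel
$$V_\theta(\phi,\phi')=\frac{Q_\theta(\phi,\phi')\Omega(\phi')}{\Lambda(\theta)\Omega(\phi)}.$$
Modulo constants it has invariant law $\Omega^2$. Let $\mathbb P_\theta$ be the law of one stationary step $(\phi,\phi')$, modulo a common constant.

Since $\mathbb E_\theta e^{tD}=\Lambda(\theta+t)/\Lambda(\theta)$, Theorem C and Chernoff's bound give
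$$\mathbb E_\theta D=pf_p'(\theta),\qquad\mathbb E_\theta|D/p-h(\theta,L)|\to0.\tag{15}$$
Also $\mathbb E_\theta e^{H/2}\le\Lambda(\theta;L+2\log2)/\Lambda(\theta;L)\le C^p$. Let $S$ be the sum of the absolute values of the $2p$ increments. As these increments sum to zero, $S\le2H/\kappa$. Therefore
$$\|S\|_2\le Cp,\tag{16}$$
locally uniformly in $\theta$. This bounds the oscillations of $\phi$ and $\phi'$. By cyclic symmetry, it also bounds the mean absolute value of each increment by $C$.

## 5. Proof of Theorem B

Put $L=-\eta_1-\eta_2$ and $d=(\eta_1-\eta_2)/2$. The claimed value equals $\sigma=\max_{\theta\in\mathbb R}(\theta d-f(\theta,L))$. The maximum is attained at the unique $\theta$ with $h(\theta,L)=d$.

Given layers $\phi^0,\dots,\phi^M\in\mathbb R^p$, assign the height $\phi^j_k+(j/2-k)L$ to the site $(j,k)$. Take $e_1=(-1,0)$ and $e_2=(1,1)$ as lattice directions. Then $\sum_jH(\phi^j,\phi^{j+1})$ is the interface energy on a cylinder. The configuration $\phi^j_k=-jd$ has slope $\eta$.

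Fix $N$. Pack the cylinder with $n_b$ disjoint $N\times N$ boxes, and let $\mathcal K$ be the complement of their interiors. This set is connected and contains the first and last layers. Letting $M\to\infty$ and then $p\to\infty$, we can arrange that
$$\frac{n_b}{pM}\to\frac1{N^2},\qquad\limsup\frac{|\mathcal K|}{pM}\le\frac4N.$$

*Lower bound on $Z_N$.* Choose $\theta_p\to\theta$ with $f_p'(\theta_p)=d$. Run the stationary chain $V_{\theta_p}$, pinned by $\phi^0_0=0$. Its mean has slope $\eta$. The density $\varrho$ of its values on $\mathcal K$ satisfies
$$\varrho\le\|\Omega\|_\infty^2\,\Lambda(\theta_p)^{-M}e^{\theta_p\sum_jD(\phi^j,\phi^{j+1})}\prod_{\text{boxes}}Z_{\rm box},$$
where $Z_{\rm box}$ is the partition function of a box with the given boundary values.

By Prékopa's theorem, $\log Z_{\rm box}$ is concave in those values. Jensen's inequality then gives $\mathbb E\log Z_{\rm box}\le\log Z_N(\eta)$. On the other hand, compare $\varrho$ with the law of independent two-sided exponential increments along a spanning tree of $\mathcal K$. Positivity of relative entropy and (16) give $\mathbb E\log\varrho\ge-C|\mathcal K|$. Dividing by $pM$ and taking limits,
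$$-N^{-2}\log Z_N(\eta)\le\sigma+C/N.$$

*Upper bound on $Z_N$.* Use the parameter $L+4\varepsilon$. Integrate $\prod_jQ_\theta(\phi^j,\phi^{j+1})$ over configurations with $|\phi^j_k+jd|\le\varepsilon$ on $\mathcal K$. By the norm bound on $L^2(\mathbb R^p)$, the result is at most $(2\varepsilon)^p\Lambda(\theta;L+4\varepsilon)^M$.

The change of parameter multiplies each edge energy by $e^{-2\varepsilon}$, which compensates for the displacements on $\mathcal K$. So the integral is at least
$$e^{\theta dpM-C_\varepsilon|\mathcal K|}Z_N(\eta)^{n_b}.$$
Hence $-N^{-2}\log Z_N(\eta)\ge\theta d-f(\theta,L+4\varepsilon)-C_\varepsilon/N$. Let $N\to\infty$ and then $\varepsilon\to0$. ∎

## 6. A monotone growth model

For $v=(n,m,k)\in\mathbb Z^3$, call $|v|=n+m$ its time. Its *lower parents* are $(n-1,m,k)$ and $(n,m-1,k)$. Its *upper parents* are $(n-1,m,k-1)$ and $(n,m-1,k-1)$.

Let $U_v$ be independent uniform variables. The growth rule sets $\chi(v)$ equal to the $U_v$-quantile of the density proportional to
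$$e^{-\mu t-Ae^{-t}-A'e^t},\qquad A=\sum_{\text{lower parents}}e^{\chi},\qquad A'=\sum_{\text{upper parents}}e^{-\chi}.\tag{17}$$
This is a Whittaker version of the dynamics of Borodin and Ferrari [BF]. By monotone likelihood ratios, the output is nondecreasing in each parent. Adding a constant to all parents adds that constant to the output. So the rule is $1$-Lipschitz in the supremum norm.

Define the *wedge field* $\hat\lambda$ on $\mathcal W$ by this rule, with the following conventions. Parents with $k=0$ equal $+\infty$. Lower parents outside $\mathcal W$ equal $-\infty$, except that $A=1$ at the ridge sites $(n,n,n)$.

**Lemma 6.** *For each $v\in\mathcal W$, the variables $\hat\lambda(v)$ and $\lambda(v)$ have the same law.*

*Proof.* Let $Y$ be a Young diagram. If $(n,m)$ is the last cell of a diagonal of $Y$, place $\hat\lambda(n,m,k)$ in the cell $(n-k+1,m-k+1)$. We claim that this array has density proportional to
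$$\exp\Big(-e^{-\phi(1,1)}-\sum_{c,\,i}e^{\phi(c)-\phi(c+e_i)}-\mu\sum_d\epsilon_d\Sigma_d\Big).$$
Here $\Sigma_d$ is the sum over diagonal $d$. The sign $\epsilon_d$ is $+1$ if that diagonal has a removable cell, $-1$ if it has an addable cell, and $0$ otherwise. For a square this is (K1), so the claim proves the lemma.

The claim is clear for one cell. Add a cell $(n,m)$ on diagonal $d$. This changes $\epsilon_d$ from $-1$ to $+1$, and lowers $\epsilon_{d\pm1}$ by one. Under the claimed new density, the conditional law of diagonal $d$ is exactly (17). It remains to check that the marginal of the other diagonals is unchanged.

Let $r=n\wedge m$, and let $A_k,A'_k$ be the coefficients in (17) at $(n,m,k)$, so that $A_1'=0$. Integrating out the old diagonal gives
$$\prod_{k=2}^r\int e^{\mu t-A_ke^{-t}-A'_ke^t}dt.$$
Integrating out the new one gives the product over $1\le k\le r$, with $-\mu$ in place of $\mu$. By (10), the ratio of new to old is
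$$\Gamma(\mu)A_1^{-\mu}\prod_{k=2}^r(A'_k/A_k)^\mu=\Gamma(\mu)e^{-\mu(\Sigma_{d-1}+\Sigma_{d+1})}.$$
This cancels the change in $\epsilon_{d\pm1}$. ∎

**Lemma 7.** *Suppose that $\chi(v)$ is computed in $t$ time steps from deterministic data, either in $\mathbb Z^3$ or in the wedge. Then $\|\chi(v)-\mathbb E\chi(v)\|_r\le C_rt^{2/3}$ for every $r<\infty$.*

*Proof.* At displacement $s$ from its minimum, the potential in (17) has increased by at least $\mu(e^{-s}-1+s)$. So the maximum of the normalised density is at least some $c_\mu>0$, uniformly in $A$ and $A'$.

For a log-concave law, the density at the $U$-quantile is concave in $U$. It is therefore at least $c_\mu\min(U,1-U)$. So the output lies within $c_\mu^{-1}|\log\min(U,1-U)|$ of the median.

Reveal the noise one time layer at a time. Each layer has $O(t^2)$ relevant sites. By the Lipschitz property, each martingale difference has $L^r$ norm $O(\log(t+1))$. Burkholder's inequality finishes the proof. ∎

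By a union bound, any polynomial number of such values are simultaneously within $o(t)$ of their means, both in probability and in $L^1$.

**Lemma 8 (planes are preserved).** *Fix $(\theta,L)\in\mathbb R^2$, and run (17) on $\mathbb Z^3$ from the data $\Pi=\Pi_{\theta,L}$ at time $0$. For $|v|=t$, the number $c_t=\mathbb E\chi(v)-\Pi(v)$ does not depend on $v$, and $c_t=o(t)$.*

*Proof.* The first claim is translation invariance. For the second, choose an odd $p\in\{t,t+1\}$, put $M=t^3$, and make the noise $p$-periodic in $k$.

*A stationary solution.* Consider fields of the form
$$\chi(n,m,k)=\phi_k(n,m)+\big(\tfrac{n+m}2-k\big)L,\qquad\phi(n,m)\in\mathbb R^{\mathbb Z/p}.$$
The rule samples $\phi(n,m)$ with density proportional to
$$Q_\theta(\phi(n-1,m),\cdot)\,Q_{\mu-\theta}(\phi(n,m-1),\cdot).$$
Let $(\phi(n,-n))_{n\in\mathbb Z}$ be a stationary chain, modulo constants, with kernel $V_\theta V^*_{\mu-\theta}$, where $*$ denotes time reversal. The rule samples exactly the intermediate states of this chain. These form a stationary chain with kernel $V^*_{\mu-\theta}V_\theta$, which equals $V_\theta V_{\mu-\theta}^*$ by §4.1.

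By induction, every step in the $n$ direction has law $\mathbb P_\theta$, and every step in the $m$ direction has law $\mathbb P_{\mu-\theta}$. Call this field $\chi^{\rm st}$, normalised by $\sum_k\phi_k(0,0)=0$. We have
$$(\chi^{\rm st}-\Pi)(n,m,k)=\phi_k(n,m)+n\,h(\theta,L)+m\,h(\mu-\theta,L).$$
By (15), the average of this over $k$ changes by $o(1)$ in $L^1$ at each step. By (16), its oscillation in $k$ is $O(p)$ in $L^2$.

Let $v_*=(M,0,0)$. The maximum of $|\chi^{\rm st}-\Pi|$ over $v_*$ and its time-zero ancestors therefore has mean at most $o(M)+Cp\sqrt M=o(M)$. Let $\chi^0$ start from $\Pi$ and use the same periodic noise. The Lipschitz property gives
$$\mathbb E|\chi^0(v_*)-\Pi(v_*)|=o(M).\tag{18}$$

*Removing periodicity.* Let $v$ be $v_*$ or an ancestor of it, at a time $jt\geq t$. Restart the periodic evolution from $\Pi$ at time $(j-1)t$, and let $\Pi(v)+E_v$ be the value obtained at $v$. This computation uses noise at only $t\le p$ consecutive values of $k$. So $E_v$ has the same law as in the nonperiodic model.

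There are polynomially many such $v$, so Lemma 7 gives $\mathbb E\max_v|E_v-c_t|=o(t)$. Applying monotonicity and the additive invariance of the rule in each of the $M/t$ blocks,
$$\Big|\chi^0(v_*)-\Pi(v_*)-\frac Mtc_t\Big|\le\frac Mt\max_v|E_v-c_t|.$$
Together with (18), this gives $c_t/t\to0$. ∎

## 7. Proof of Theorem A

Put $\ell(v)=\mathbb E\lambda(v)=\mathbb E\hat\lambda(v)$ and $\mathcal W_N=\mathcal W\cap\{|v|\le N\}$. By Lemmas 6 and 7, a union bound and the Borel–Cantelli lemma, it suffices to prove
$$\max_{\mathcal W_N}|\ell-u|=o(N).\tag{19}$$

### 7.1 Boundary estimates

First, (19) holds on the sites with $k=1$ or $k=n\wedge m$. Indeed, (K2), (K3) and concentration give convergence of the rescaled means in each nondegenerate direction. In the degenerate directions, $\ell(n,1,1)=-n\psi(\mu)$ and $\ell(k,k,k)=-\psi(k\mu)$. Appending one step to a path shows that
$$\ell(n,m,1)+(n+m)\psi(\mu)\qquad\text{and}\qquad-\ell(k+d,k,k)-d\,\psi(\mu)$$
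are nondecreasing in $(n,m)$ and in $(k,d)$ respectively. Monotone functions that converge pointwise to a continuous limit converge locally uniformly. The case $n<m$ follows by symmetry.

**Lemma 9.** *Let $v_N\in\mathcal W_N$, with $v_N/N\to z=(x,y,\alpha)$.*

*(a) If $\alpha=0$, then $\limsup\ell(v_N)/N\le u(z)$.*

*(b) If $\alpha=x\wedge y$, then $\liminf\ell(v_N)/N\ge u(z)$.*

*Proof.* (a) For $j\geq1$, the field $\hat\lambda(\cdot+(j,j,j))$ on $\mathcal W$ obeys the wedge rule with shifted noise, except that its parents with $k=0$ are finite. By monotonicity,
$$\ell(n,m,k)\le\ell(n-k+1,m-k+1,1).$$
Now use the estimate for $k=1$.

(b) By symmetry, write $v_N=(n,k+j,k)$ with $n\ge k+j$ and $j=o(N)$. We may assume $j\ge1$. Put
$$Z=\max_{i\le k}|\hat\lambda(i,i+j-1,i)|.$$
On levels up to $k$, the field $\hat\lambda(\cdot+(0,j,0))+Z$ obeys (17), with values of $A$ at least as large as those given by the wedge conventions. Hence $\ell(n,k+j,k)+\mathbb EZ\ge\ell(n,k,k)$. The estimate for $k=n\wedge m$, concentration and $u^-(x,x)=0$ give $\mathbb EZ=o(N)$. ∎

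### 7.2 Comparison

The argument follows the method of Barles and Souganidis for monotone schemes [BS].

*Upper bound.* Suppose that $\max_{\mathcal W_N}(\ell-u)\ge4\delta N$ along a subsequence, for some $\delta>0$. Choose $\varepsilon>0$ so that $\tilde u=u(\cdot+(\varepsilon,\varepsilon,0))$ is within $\delta$ of $u$ on $\overline{\mathcal C}\cap\{x+y\le1\}$. Let $v_N\in\mathcal W_N$ maximise
$$\ell(v)-N\tilde u(v/N)-\delta|v|.$$
Then
$$\ell(v_N)\ge u(v_N)+\delta N.\tag{20}$$
Pass to a subsequence with $v_N/N\to z=(x,y,\alpha)$. Lemma 9(a) forces $\alpha>0$, so $z+(\varepsilon,\varepsilon,0)\in\mathcal C$. By Proposition 3, $\tilde u$ is smooth near $z$, and its differential at $z$ is one of the planes $\Pi=\Pi_{\theta,L}$.

Take $t=\lfloor\beta N\rfloor$ with $\beta>0$ small, and consider the cone of ancestors of $v_N$ back to time $|v_N|-t$. This cone avoids $\{k\le0\}$. For $v\in\mathcal W$ in its base, maximality and Taylor's theorem give, for large $N$,
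$$\ell(v)\le\ell(v_N)+\Pi(v-v_N)-\delta t/2.$$
By concentration, with probability tending to one, $\hat\lambda$ lies below the affine function
$$\Xi(v)=\ell(v_N)+\Pi(v-v_N)-\delta t/3$$
at all these sites.

Run the rule in $\mathbb Z^3$ from the data $\Xi$ on the base, with the same noise, and call the result $\chi$. By Lemmas 7 and 8, $\chi=\Xi+o(N)$ throughout the cone, in probability.

We claim that $\hat\lambda\le\chi$ on the part of the cone in $\mathcal W$, with probability tending to one. This follows by induction in time from monotonicity, since lower parents equal to $-\infty$ only decrease $\hat\lambda$. The only sites needing attention are the ridge sites, where $A=1$.

For small $\beta$, ridge sites occur in the cone only if $z$ is on the ridge. In that case $u(z)=0$, so (20) gives $\ell(v_N)\ge\delta N-o(N)$. For small $\beta$, we then have $\chi>0$ throughout the cone with probability tending to one. So its coefficients $A$ exceed $1$, and the induction goes through.

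It follows that $\hat\lambda(v_N)\le\ell(v_N)-\delta t/4$ with probability tending to one. This contradicts Lemma 7.

*Lower bound.* Suppose that $\min_{\mathcal W_N}(\ell-u)\le-4\delta N$ along a subsequence. This time take $\tilde u=u(\cdot+(\varepsilon,\varepsilon,\varepsilon))$, again within $\delta$ of $u$. Let $v_N$ minimise $\ell(v)-N\tilde u(v/N)+\delta|v|$. Then $\ell(v_N)\le u(v_N)-\delta N$.

By Lemma 9(b), a subsequential limit $z$ of $v_N/N$ has $\alpha<x\wedge y$. So $\tilde u$ is smooth near $z$, and its differential there is a plane $\Pi=\Pi_{\theta,L}$. For small $\beta$, the cone of ancestors avoids $\{k\ge n\wedge m\}$. As before, with probability tending to one, $\hat\lambda$ lies above
$$\ell(v_N)+\Pi(v-v_N)+\delta t/3$$
on the part of the base in $\mathcal W$.

The only boundary convention met in the cone is the value $+\infty$ at $k=0$, which only increases $\hat\lambda$. Comparison with the evolution of this affine function gives $\hat\lambda(v_N)\ge\ell(v_N)+\delta t/4$ with probability tending to one. This again contradicts Lemma 7.

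This proves (19), and with Proposition 3 it proves Theorem A. ∎
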